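\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{bigtheo}{Theorem}\renewcommand{\thebigtheo}{\Alph{bigtheo}}
\newtheorem{bigcory}[bigtheo]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathcal C}\newcommand{\HH}{\mathcal H}\newcommand{\OO}{\mathcal O}
\newcommand{\h}{\mathfrak h}\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}

\title{\bf Dulac map and time for planar vector fields with real exponents: Finiteness of limit cycles and critical periods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider planar vector fields whose components are rational functions of the coordinates and of finitely many real powers of polynomials. In general they are not analytic, or even subanalytic, along their polycycles. Our main result, Theorem~\ref{A}, shows that such a vector field has finitely many limit cycles, period annuli and critical periodic orbits, with no hypothesis on the exponents or on the singular points. To prove it we construct a Hardy field, closed under composition, that contains the Dulac maps and Dulac times of all the hyperbolic and semi-hyperbolic vertices that can occur. The proof does not use the finiteness theorems known for polynomial vector fields.
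\end{abstract}

\tableofcontents

\section{Introduction and statements of main results}

The return map along a polycycle is a composition of Dulac maps, and the return time is a sum of Dulac times. At a hyperbolic saddle both have expansions in powers and logarithms. Mar\'{\i}n and Villadelprat compute the first coefficients in \cite{MV} and use them in \cite{MV2} to study the critical periods of quadratic centers. Behind such computations lie two questions that finitely many coefficients cannot settle: can limit cycles accumulate on a polycycle, and can critical periodic orbits do so? The difficulty comes from the semi-hyperbolic vertices, because in their presence a function can have zero expansion without being zero. In this paper we answer both questions for the following class.

\begin{defi}
Let $F_1,\dots,F_k\in\R[x_1,x_2]$, with $k\ge0$, and let $U=\{F_1>0,\dots,F_k>0\}$. A \emph{vector field with real exponents} is a vector field
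\[
X=\frac{1}{P_0}\big(P_1\partial_{x_1}+P_2\partial_{x_2}\big)\quad\text{on }U\setminus\{P_0=0\},
\]
where each $P_i$ is a finite sum of terms $p\,F_1^{\alpha_1}\cdots F_k^{\alpha_k}$ with $p\in\R[x_1,x_2]$ and $\alpha\in\R^k$.
\end{defi}

Since $X$ is analytic in its domain, a periodic orbit is either isolated (a \emph{limit cycle}) or lies in a maximal open annulus of periodic orbits (a \emph{period annulus}). In the second case it is \emph{critical} if it is an isolated critical point of the period function.

\begin{bigtheo}\label{A}
A vector field with real exponents has finitely many limit cycles, finitely many period annuli and finitely many critical periodic orbits.
\end{bigtheo}

The class contains all the power-law systems $\dot x_i=\sum_j c_{ij}x_1^{a_j}x_2^{b_j}$ and, after passing to logarithmic coordinates, all the systems whose components are sums of exponentials of real linear forms. The exponents must be real: if $h=\re\,(x_1^2+x_2^2)^{1+i}$, then $(x_1h-x_2)\partial_{x_1}+(x_2h+x_1)\partial_{x_2}$ has infinitely many limit cycles.

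For polynomial vector fields the assertion on limit cycles is Dulac's problem, and we claim no novelty for that case. It is the subject of the monographs of \'Ecalle \cite{Ec} and Ilyashenko \cite{Il}; see Yeung \cite{Ye} for a gap in the latter and for the status of both. A bound depending only on the degree is the main theorem of the recent preprint \cite{OA}. These statements do not cover irrational exponents, and rational approximation does not help because it makes the degree unbounded.

With regard to critical periodic orbits, Chicone and Dumortier \cite{CD} proved that they do not accumulate in a compact part of the domain of an analytic vector field. This leaves open the unbounded period annuli, even for polynomial vector fields, and for analytic ones accumulation at infinity does occur \cite{Wa}. Marde\v si\'c and Saavedra \cite{MS} settled the case of hyperbolic polycycles, and some semi-hyperbolic polycycles of quadratic centers are treated in \cite{MSV}.

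Theorem~\ref{A} has the following consequence for polynomial systems in any dimension.

\begin{bigcory}\label{B}
Suppose that a polynomial vector field on $\R^d_{>0}$ has $d-2$ independent first integrals of the form $z_1^{\gamma_1}\cdots z_d^{\gamma_d}$ with $\gamma\in\R^d$. Then its restriction to each common level surface has finitely many limit cycles and finitely many critical periodic orbits.
\end{bigcory}

Indeed, two of the $z_i$ are coordinates on the surface and the others are monomials in them. This applies to the Lotka--Volterra systems $\dot z_i=z_i(r_i+\sum_ja_{ij}z_j)$ for which the matrix $(r\,|\,a)$ has rank two.

We deduce Theorem~\ref{A} from a non-oscillation theorem, whose statement needs two definitions. A \emph{quadratic domain} is a set $Q=\{\zeta\in\C:\re\zeta>R+R|\im\zeta|^{1/2}\}$ with $R>0$. A function on $Q$ \emph{has a Dulac expansion} if, for every $M$, it differs by $O(e^{-M\re\zeta})$ from a finite sum of terms $c\,\zeta^ke^{\lambda\zeta}$ with $c\in\C$, $k\in\Z_{\ge0}$ and $\lambda\in\R$.

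\begin{defi}\label{special}
An \emph{almost regular function} is a holomorphic function on a quadratic domain that has a Dulac expansion.

A \emph{lateral sum} is a function $g(w)$, holomorphic on $\Sigma=Q\cup\{|w|>R,\ 0\le\arg w<\theta\}$ for some $\theta>\pi$, that admits a \emph{companion} $\tilde g$. This is a bounded $C^\infty$ function of $\omega=\log w$, with $\omega$ in a quadratic domain, such that:
\begin{enumerate}[$(a)$]
\item $\tilde g$ has a Dulac expansion in $\omega$;
\item $\partial\tilde g/\partial\bar\omega$ and each of its derivatives is $O(e^{-c|w|})$ for some $c>0$;
\item on $\Sigma$, the difference $g-\tilde g$ is $O(e^{-c|w|})$ for $\arg w\ge0$ and $O(e^{-c\re w})$ for $\arg w\le0$.
\end{enumerate}
\end{defi}

By the Cauchy--Pompeiu formula on unit discs, both classes are closed under differentiation after shrinking the domains. A companion of $g'$ is $\partial\tilde g/\partial w$, so all the derivatives of a lateral sum are bounded.

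\begin{defi}\label{class}
Let $\CC$ be the smallest set of germs at $s=0^+$ of complex-valued functions that contains $s$ and the constants and is closed under the following operations:
\begin{enumerate}[(O1)]
\item sums, products, and quotients by germs without zeros;
\item $\log f$ for $f$ without zeros, and $e^f$ for real $f$;
\item $G(f_1,\dots,f_k)$ for $G$ holomorphic at $0\in\C^k$ and $f_i\to0$;
\item $g(f)$ for $g$ almost regular and real $f\to+\infty$;
\item $g(f)$ for $g$ a lateral sum, provided that $f-F$ is bounded for some real $F\in\CC$ with $F\to+\infty$.
\end{enumerate}
We denote by $\HH$ the set of real-valued germs in $\CC$.
\end{defi}

\begin{bigtheo}\label{C}
A nonzero element of $\CC$ has no zeros near $s=0$, and $\CC$ is closed under differentiation. Hence $\HH$ is a Hardy field. Moreover $f\circ g\in\HH$ whenever $f,g\in\HH$ and $g\to0^+$.
\end{bigtheo}

\begin{bigtheo}\label{D}
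Let $\gamma_1,\gamma_2,\dots$ be distinct periodic orbits of a vector field with real exponents. After passing to a subsequence, there is a transverse arc $\sigma(s)$, $0<s<s_0$, such that $\gamma_k$ passes through $\sigma(s_k)$ with $s_k\to0$, and such that the return map and the return time on $\sigma$ are defined for small $s$ and belong to $\HH$.
\end{bigtheo}

Hardy fields containing the Dulac maps of analytic hyperbolic saddles are constructed in \cite{Sp,GKS}, and an o-minimal structure for the non-resonant ones in \cite{KRS}. \'Ecalle's analyzable functions \cite{Ec} are designed to include the analytic semi-hyperbolic saddles.

Several of the ideas that we use come from earlier work. Almost regular functions, and Phragm\'en--Lindel\"of arguments for functions with small Stokes jumps, are due to Ilyashenko \cite{Il}. Lateral sums are modeled on the sectorial normalizations of Martinet and Ramis \cite{MR}; see \cite{RSS} for summability with real exponents. Replacing jumps by a small $\db$ is in the spirit of Dyn'kin \cite{Dy}, and our scales are an analytic form of van der Hoeven's transbases \cite{vdH}. The closest antecedent of Section~\ref{s2} is the separation theorem of \cite{OA}, which also uses ordered scales, nested complex bands and weighted Cauchy corrections. We work with only one lateral determination, on strips enlarged on one side, and we prove everything that we need. Our results concern individual vector fields and give no bound that is uniform in the coefficients or the exponents.

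Section~\ref{s2} contains the proof of Theorem~\ref{C}. In Section~\ref{s3} we show that the Dulac maps and times belong to $\HH$, and in Section~\ref{s4} we prove Theorems~\ref{D} and~\ref{A}. Appendix~\ref{apA} gives the Phragm\'en--Lindel\"of principle and Appendix~\ref{apB} the reduction of singularities with real exponents.

\section{Proof of Theorem \ref{C}}\label{s2}

We shall represent a germ by a list of almost holomorphic functions on nested strips, one strip for each order of growth involved in its construction. If the germ has no leading term, then smallness propagates from each strip to the next, and on the last one it forces the germ to vanish.

In this section germs are taken at $x=+\infty$, we write $z=x+iy$, and $e_k$ is the $k$th iterate of $\exp$. The letters $c,C,\delta$ denote positive constants that may change, and $M$ is arbitrarily large. Let $\h$ be a Hardy field that contains $\R$ and $x$ and is closed under $\exp$ and $\log$. We use freely the following facts \cite{Ro}. The elements of $\h$ are eventually monotone. The relations $O$, $o$ and $\sim$ with a germ tending to $0$ or $\infty$ can be differentiated. If $f\to+\infty$ then $f'=o(f^{3/2})$.

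Take $\ell_1,\dots,\ell_n\in\h$, set $\Phi_j=e^{\ell_j}$, $p_j=\ell_j'$ and $\mu_j=e^{-x}/p_j$, and assume that
\begin{equation}\label{gaps}
\ell_1=e_N\text{ with }N\ge2,\qquad \ell_{j+1}-\ell_j\ge c\,\Phi_1 .
\end{equation}
Then $\ell_j^{-2}=o(\mu_j)$ and $p_j(x+O(1/p_j))\sim p_j(x)$. For $a>0$ we define
\[
D_j^a=\big\{|y|\,p_j(x)<\tfrac\pi2-a\mu_j(x)\big\},\qquad
D_j^{a+}=D_j^a\cup\Big\{0\le y<\frac{\pi}{p_{j-1}+p_j}\Big\}\quad(j\ge2).
\]
A function or an estimate \emph{on $D_j$} is one that is defined, or holds, on $D_j^a$ for every $a>0$ and $x>x_0(a)$. The constants may depend on $a$. We use $D_j^+$ in the same way. Our weights are
\[
V_j=\Phi_j(x)\cos(yp_j(x))\ \text{ on }D_j,\qquad
W_j=\begin{cases}V_j&\text{if }y\le0\\ \Phi_j(x)&\text{if }y>0\end{cases}\ \text{ on }D_j^+ .
\]
For $i<j$ we have
\begin{equation}\label{weights}
D_j^+\subset D_{j-1},\qquad V_j\ge\Phi_j^{2/3}\text{ and }V_i=o(V_j)\text{ on }D_j,\qquad V_i=o(W_j)\text{ on }D_j^+ .
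\end{equation}
To see this put $\Lambda=\ell_j-\ell_i$. If $i=j-1$ then $|y|p_i<\frac\pi2\big(1-\Lambda'/(2p_i+\Lambda')\big)$ on $D_j^+$, and $\Lambda'\to\infty$ gives the inclusion. On $D_j$ we have $\cos(yp_j)\ge c\mu_j$ and $\cos(yp_i)\le\cos(yp_j)+|y|\Lambda'$. Hence $V_j\ge c\Phi_j\mu_j$ and $V_i/V_j\le e^{-\Lambda}(1+Ce^x\Lambda')\to0$.

\begin{defi}\label{tower}
A \emph{tuple of level $j$} is a list $f=(f_j,\dots,f_n)$ of $C^1$ functions, with $f_j$ on $D_j$ and $f_m$ on $D_m^+$ for $m>j$. Its \emph{germ} is the restriction of $f_n$ to the real axis. We operate componentwise, and we regard a tuple of level $j-1$ as one of level $j$ by dropping its first component and restricting the second.

Fix tuples $\varphi_j=(\varphi_{j,m})_m$, where all the components of $\varphi_1$ are $e_{N+1}(z)$ and, for $j\ge2$, $\varphi_j$ has level $b(j)<j$. A tuple $f$ of level $j$ is \emph{admissible} if:
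\begin{enumerate}[(C1)]
\item $f_m=O(e^{CV_j})$ and $\nabla f_m=O(e^{C\Phi_m})$ for all $m$.
\item $\db f_n=0$. For $m<n$, $\db f_m=O(\exp(-c|\varphi_{m+1,m}|))$ on $D_m$. For $m>j$, also $\db f_m=O(\exp(-ce^x\Phi_m))$ on $D_m^+$.
\item $f_m-f_{m-1}=O(e^{-cW_m})$ on $D_m^+$ for $m>j$.
\end{enumerate}
Let $K_0=\C$. Let $K_j$ be the set of admissible tuples $f$ of level $j$ such that, for every $M$, there is a finite sum $S=\sum_kc_ke^{\lambda_k\varphi_j}$, with $c_k\in K_{j-1}$ and $\lambda_k\in\R$, for which
\begin{equation}\label{approx}
f_j-S_j=O(e^{-MV_j})\quad\text{on }D_j .
\end{equation}
We say that $f$ has \emph{principal monomial} $\kappa e^{\alpha\cdot\varphi}$, with $\kappa\in\C\setminus\{0\}$ and $\alpha\in\R^j$, if
\[
f_j=\kappa\exp\Big(\sum_{i\le j}\alpha_i\varphi_{i,j}\Big)\big(1+O(e^{-\delta V_1})\big)\quad\text{on }D_j .
\]
It is \emph{large of rank $b$} if the last nonzero entry of $\alpha$ is $\alpha_b>0$.

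These data form a \emph{scale} if, for each $j\ge2$, the tuple $\varphi_j$ belongs to $K_{b(j)}$, is large of rank $b(j)$, and its germ differs from $\Phi_j$ by a bounded function.
\end{defi}

From now on we work in a scale. The first lemma describes the complex behavior of the $\varphi_j$ in terms of real data.

\begin{lem}\label{geom}
The following assertions hold:
\begin{enumerate}[$(a)$]
\item Let $f\in K_b$ be large of rank $b$, and suppose that its germ differs from some $F\in\h$ by a bounded function. Then, for $|y|F'/F\le4$,
\[
|f_b(z)|\sim F(x),\qquad \arg f_b(z)=yF'(x)/F(x)+O\big((\log F)^{-2}\big).
\]
The same holds for $e_{N+1}(z)$ with $F=\Phi_1$.
\item For $r\ge j$, on the domain of $\varphi_{j,r}$ we have $|\varphi_{j,r}|\sim\Phi_j$, and on its intersection with $D_j$ we have $\re\varphi_{j,r}\sim V_j$.
\item For each $m<n$ there are $i\le m$ and $\beta>0$ such that $\ell_{m+1}-\ell_m\sim\beta\Phi_i$ and $\log|\varphi_{m+1,m}|-\ell_m\sim\beta V_i$ on $D_m$.
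\end{enumerate}
\end{lem}

\begin{proof}
Assertion $(a)$ for $\varphi_j$ implies $(b)$ for $\varphi_j$, by (C3) and $\ell_j^{-2}=o(\mu_j)$. We argue by induction, assuming $(b)$ for all $j\le b$. By \eqref{weights}, if $\alpha_i$ is the last nonzero entry of $\alpha\in\R^b$, then
\begin{equation}\label{monom}
\log|e^{\alpha\cdot\varphi}|\sim\alpha_iV_i .
\end{equation}
By (C3), a principal monomial of a tuple of level at most $b$ is then valid for its later components too.

Assertion $(c)$ for $m=b\ge2$ follows by applying \eqref{monom} to the quotient of the principal monomials of $\varphi_{b+1}$ and $\varphi_b$, which tends to infinity on the real axis. For $m=1$ we use the principal monomial of $\varphi_2$ and $\ell_1=o(V_1)$. In particular $|\varphi_{b+1,b}|\ge\Phi_b$ if $b<n$.

Let us prove $(a)$ in rank $b$. Put $\ell=\log F\sim\alpha_b\Phi_b$, so that $\ell^{(k)}\sim\ell\,p_b^k$ for $k\le3$. On the disc $|z-x|\le1/p_b(x)$, which lies in $D_b$, the principal monomial provides a branch $\log f_b=O(\ell)$. We choose it equal to $\ell+O(1/F)$ on the real axis. By (C2) we have $\db\log f_b=O(e^{-c\ell})$, so subtracting a Cauchy transform changes $\log f_b$ by $O(e^{-c\ell})$ and makes it holomorphic.

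By Cauchy's estimates, on the smaller disc $|z-x|\le4/\ell'(x)$ the function $\log f_b$ is a quadratic polynomial up to $O(\ell p_b^3/\ell'^3)=O(\ell^{-2})$. On the real diameter, and therefore on the whole disc, this polynomial differs by $O(\ell^{-2})$ from the Taylor polynomial of $\ell$. Thus
\[
\log f_b(x+iy)=\ell+iy\ell'-\tfrac12y^2\ell''+O(\ell^{-2}),\qquad y^2\ell''=O(1/\ell),
\]
which is $(a)$. The induction starts with $\log\varphi_1=e_N$. The same argument applies to it, with $e_{N-1}'$ in place of $p_b$, because $e_N(z)=O(e_N(x))$ for $|z-x|\le1/e_{N-1}'(x)$.
\end{proof}

By Lemma~\ref{geom} and \eqref{weights}, the errors in (C2) absorb factors $e^{C\Phi_m}$ and those in (C3) absorb factors $e^{CV_j}$. Hence the admissible tuples of level $j$ form a ring that contains every $e^{\lambda\varphi_j}$. The elements of $K_{j-1}$ are bounded by $e^{o(V_j)}$ on $D_j$. It follows that $K_j$ is a ring containing $K_{j-1}$, and that an admissible tuple belongs to $K_j$ as soon as \eqref{approx} holds for every $M$ with some $S\in K_j$.

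We say that a function is \emph{flat on $D_m$} if it is $O(e^{-MV_m})$ there for every $M$. A tuple is \emph{null} if each $f_m$ is flat on $D_m$ and $f_n=0$. The next lemma is the key step, and it is the reason for enlarging the strips on their upper side.

\begin{lem}\label{null}
An admissible tuple $f$ of level $j$ with $f_j$ flat on $D_j$ is null.
\end{lem}

\begin{proof}
We apply Lemma~\ref{PL} several times. For the strip $D_m^a$ its function $\Theta$ satisfies $\Theta\asymp\Phi_m$, since $\Theta'/\Theta=p_m+O(e^{-x})$. Suppose that $f_m$ is flat on $D_m$ with $m<n$, and put $\Lambda=\ell_{m+1}-\ell_m\sim\beta\Phi_i$, as in Lemma~\ref{geom}$(c)$.

\emph{Step 1. On the real axis, $f_m=O(\exp(-\Phi_me^{4\Lambda/5}))$.}

Assume first that $p_i=o(p_m)$. Then $V_i\sim\Phi_i$ on $D_m$, so $|\varphi_{m+1,m}|=\Phi_me^{(1+o(1))\Lambda}$ and we can apply Lemma~\ref{PL}$(a)$ with $E=\Phi_me^{9\Lambda/10}$. The claim follows because $\Lambda'/\Lambda\sim p_i=o(p_m)$ implies $\Lambda(x-C/p_m)\sim\Lambda(x)$.

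Otherwise $p_i\asymp p_m$, and $V_i\ge\Phi_m^{c}$ by \eqref{weights}. We first take $E=\exp(\ell_m^3)$ on $D_m$ and obtain $f_m(x)=O(\exp(-\exp(\ell_m^3/2)))$. This allows us to apply the lemma on the narrower strip $|y|<\pi/(4\ell_mp_m)$, for which $\Theta\asymp\exp(\ell_m^2)$. There $V_i\sim\Phi_i$ and $p_i=o(\ell_mp_m)$, so we conclude as in the first case.

\emph{Step 2. On the real axis, $f_{m+1}=O(e^{-M\Phi_{m+1}})$ for every $M$.}

By (C3), $f_{m+1}$ is bounded on $D_{m+1}^{a+}$ and satisfies the estimate of Step~1. For this strip, $\Theta'/\Theta$ is the harmonic mean of $p_{m+1}+O(e^{-x})$ and $(p_m+p_{m+1})/2$. It is at most their arithmetic mean, which is $p_{m+1}-\Lambda'/4+O(e^{-x})$. Hence $\Theta\le C\Phi_me^{3\Lambda/4}$. Since $3/4<4/5$, Lemma~\ref{PL}$(a)$ applies with $E=ce^x\Phi_{m+1}$ and gives the claim.

\emph{Step 3. The function $f_{m+1}$ is flat on $D_{m+1}$.}

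We apply Lemma~\ref{PL}$(b)$ on $D_{m+1}^{a/2}$ with the same $E$. The distance from a point of $D_{m+1}^a$ to the boundary of $D_{m+1}^{a/2}$ is at least $c\cos(yp_{m+1})/p_{m+1}$, so $f_{m+1}=O(e^{-MV_{m+1}})$ on $D_{m+1}^a$.

By induction $f_n$ is flat on $D_n$. It is holomorphic, so it vanishes by Lemma~\ref{PL}$(c)$.
\end{proof}

\begin{prop}\label{dich}
Every element of $K_j$ is null or has a principal monomial.
\end{prop}

\begin{proof}
This is clear for $j=0$. Let $f\in K_j$ and take the exponents $\lambda_k$ in each sum $S$ of \eqref{approx} to be distinct. The terms with null $c_k$ are flat on $D_j$. By induction the other $c_k$ have a principal monomial, so their modulus is $e^{o(V_j)}$ on $D_j$.

Suppose that for some $M$ there is a non-null $c_k$ with $\lambda_k>-M$, and take the one with the largest $\lambda_k$. Then $f=c_ke^{\lambda_k\varphi_j}(1+O(e^{-\delta V_j}))$ on $D_j$, so $f$ has a principal monomial. If there is no such $M$, then $f_j$ is flat and Lemma~\ref{null} applies.
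\end{proof}

By \eqref{monom}, the germ of $f\in K_j$ therefore controls all its components. If the germ tends to $0$ they are $O(e^{-\delta V_1})$. If it is unbounded then $f$ is large and their modulus is at least $e^{\delta V_1}$. In the remaining case they are $\kappa+O(e^{-\delta V_1})$ with $\kappa\ne0$.

Moreover, if $f$ is null or $\alpha_j\le0$, then \eqref{approx} gives a decomposition
\begin{equation}\label{trunc}
f=f^0+\varepsilon,\qquad f^0\in K_{j-1},\quad\varepsilon\in K_j,\quad\varepsilon=O(e^{-\delta V_j}).
\end{equation}
Iterating it, a large element of rank $b$ differs by $o(1)$ from an element of $K_b$ with the same principal monomial.

\begin{lem}\label{subst}
The following assertions hold:
\begin{enumerate}[$(a)$]
\item If the germs of $\eta_1,\dots,\eta_k\in K_j$ tend to $0$ and $G$ is holomorphic at $0$, then $G(\eta_1,\dots,\eta_k)\in K_j$.
\item If $f\in K_j$ has principal monomial $\kappa e^{\alpha\cdot\varphi}$, then $\log f-\alpha\cdot\varphi$ and $f^\gamma$, for $\gamma\in\R$, belong to $K_j$.
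\item Suppose that the germ of $f\in K_j$ differs by a bounded function from some $F\in\h$ with $F\sim c\,\Phi_m$ and $m\ge2$. Then $g(f)$ is the germ of an element of $K_j$ in each of these cases:
\begin{enumerate}
\item[$(c1)$] $g$ is almost regular, $j\ge m$, and $F-\sum_{2\le i\le m}\beta_i\Phi_i$ is bounded for some real $\beta_i$;
\item[$(c2)$] $g$ is a lateral sum and $\varphi_1$ does not occur in the principal monomial of $f$.
\end{enumerate}
\end{enumerate}
\end{lem}

\begin{proof}
In $(a)$ the tuple $G(\eta)$ is admissible by the chain rule. We decompose each $\eta_i$ as in \eqref{trunc} and expand $G$ at $\eta^0$. The Taylor coefficients lie in $K_{j-1}$ by induction on $j$, and the remainders give \eqref{approx}. Assertion $(b)$ follows by applying $(a)$ to $\eta=\kappa^{-1}e^{-\alpha\cdot\varphi}f-1$.

In $(c)$ the element $f$ is large of rank $b=b(m)<m$. Since $f/\varphi_m$ has a constant principal monomial, $F/\Phi_m=c+O(e^{-\delta\Phi_1})$, and so $F'/F=p_m+o(e^{-x})$. By \eqref{trunc} and Lemma~\ref{geom}$(a)$, for $r\ge\max(j,m)$,
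\begin{equation}\label{argf}
|f_r|\sim F,\qquad\arg f_r=yp_m+o(\mu_m).
\end{equation}
Thus $\re f_r\sim cV_m\ge c\,\Phi_m^{2/3}$ on $D_m$, and $f_r$ eventually takes its values there in any given quadratic domain. On $D_m^+$ it takes them in any given $\Sigma$, because $yp_m<\pi$. These statements persist if $f_r$ is moved by a bounded amount.

\emph{Case $(c1)$.} The tuple $(g(f_r))_{r\ge j}$ is admissible because $g$ and $g'$ are $O(e^{C\re\zeta})$. If $j=m$, then $e^{\lambda f}\in K_m$ by $(a)$, since $f-\sum\beta_i\varphi_i$ has a bounded germ. The Dulac expansion of $g$ then gives \eqref{approx}. If $j>m$, we use \eqref{trunc} and
\begin{equation}\label{taylor}
g(f)=\sum_{k<M}g^{(k)}(f^0)\frac{\varepsilon^k}{k!}+O\big(e^{-(M\delta-1)V_j}\big)\quad\text{on }D_j ,
\end{equation}
where $g^{(k)}(f^0)\in K_{j-1}$ by induction on $j$.

\emph{Case $(c2)$.} We define a tuple by
\[
u_r=\tilde g(f_r)\ \text{ if }r<m,\qquad u_r=g(f_r)\ \text{ if }r\ge m .
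\]
The first formula makes sense because $\re\log f_r\sim\alpha_bV_b$ and $\log f_r=O(\Phi_b)$, so that $\log f_r$ eventually lies in any quadratic domain.

Condition (C1) is clear. Condition (C3) follows from the mean value theorem and, for $r=m$, from \eqref{argf} and Definition~\ref{special}$(c)$. In $\db u_r$ the only term that is not a bounded multiple of $\db f_r$ occurs for $r<m$, and it is $O(e^{-c|f_r|+C\Phi_r})$. The germ of $f/\varphi_{r+1}\in K_r$ does not tend to $0$, so $|f_r|\ge c|\varphi_{r+1,r}|$ on $D_r$. If $r>j$, the element $f/\varphi_r\in K_{r-1}$ is large, so $|f_r|\ge e^x\Phi_r$ on $D_r^+$. This proves (C2).

If $j=b$, the Dulac expansion of $\tilde g$ gives \eqref{approx}, because $\log f$ and the powers of $f$ lie in $K_b$ by $(b)$. If $j>b$, we use \eqref{taylor} and induction again. For $j<m$ that formula is applied to $\tilde g$ and its $w$-derivatives, and the terms containing a $\bar w$-derivative are $O(e^{-c|f_j|})$, hence flat on $D_j$.
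\end{proof}

\begin{lem}\label{insert}
A scale can be enlarged in the following two ways, and in both every germ of an element of $K_n$ remains such a germ.
\begin{enumerate}[$(a)$]
\item If $N\ge3$, one can add $\log\Phi_1$ as a new first member. It does not occur in the principal monomials of the old elements.
\item Let $\Psi\in\h$ be the germ of an element of $K_n$, with $\Psi\to+\infty$ and $\Psi/\Phi_i\to0$ or $\infty$ for each $i$. Then one can add $\Psi$ to the list $\Phi_1,\dots,\Phi_n$.
\end{enumerate}
\end{lem}

\begin{proof}
In $(a)$ the old $\varphi_1$ becomes the exponential of the new one, and the conditions on the old tuples do not change.

In $(b)$, by \eqref{trunc} there is $\psi\in K_b$, large of rank $b$, whose germ is $\Psi+o(1)$. Let $j\ge b$ be the last index with $\Phi_j=o(\Psi)$. We insert an index $*$ after $j$ and put $\Phi_*=\Psi$ and $\varphi_*=\psi$. Proposition~\ref{dich} shows that \eqref{gaps} still holds. To each old tuple of level at most $j$ we add the component $f_*=f_j|_{D_*^+}$.

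Conditions (C1) and (C3) persist, since $D_{j+1}^+$ has only become smaller. If $j=n$ then (C2) is trivial. If $j<n$ then $\varphi_{j+1}/\psi\in K_j$ is large, so $|\varphi_{j+1,j}|\ge e^x|\psi_j|$ on $D_j$. Also $|\psi_j|\sim\Psi$ on $D_*^+$ by Lemma~\ref{geom}$(a)$. Hence the old bound for $\db f_j$ implies the new bounds at the indices $j$ and $*$. By induction on $i$, the old approximations \eqref{approx} now show that the old $K_i$ is contained in the new one. In particular the new data form a scale.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Fix a finite chain of operations (O1)--(O5). We show by induction on its length that there are a scale and a field $\mathbb F\supset\C(s)$ with these properties:
\begin{itemize}
\item $\mathbb F$ consists of germs of elements of $K_n$ and is closed under $d/ds$;
\item $\mathbb F$ contains $e^{\Phi_1},\Phi_2,\dots,\Phi_n$ and all the germs produced by the chain.
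\end{itemize}
We start with $n=1$, $\mathbb F=\C(s)$ and $s=e^{-\Phi_1}=1/e_{N+2}(x)$, where $N$ exceeds the length of the chain by $2$. This fixes the variable $x$.

At each stage the germs of $K_n$ form a field whose nonzero elements have no zeros, by Proposition~\ref{dich} and Lemma~\ref{subst}$(b)$. Thus the real elements of $\mathbb F$ form a Hardy field. Its closure under $\exp$ and $\log$ is a Hardy field \cite{Ro} that contains $x$ and $ds/dx$. It is therefore also a Hardy field in the variable $x$, and we take it as $\h$.

Before each operation we apply Lemma~\ref{insert}$(a)$ and adjoin the old $\Phi_1$ to $\mathbb F$. Its derivative already lies in $\mathbb F$. Then (O1), logarithms and (O3) are covered by Lemma~\ref{subst}$(a)$ and $(b)$.

Each of the other operations involves a real germ $F\in\mathbb F$. We claim that the scale can be enlarged so that $F-\sum_{i\ge2}\beta_i\Phi_i$ is bounded for some real $\beta_i$. Start with $\rho=F$. If $\rho$ is unbounded then $\Phi_1=o(\rho)$. If $\rho\sim\beta\Phi_i$ for some $i$ and $\beta\neq0$, we replace $\rho$ by $\rho-\beta\Phi_i$. This can happen only finitely many times, because $i$ decreases. If we reach an unbounded $\rho$ that is comparable to no $\Phi_i$, we insert $|\rho|$ by Lemma~\ref{insert}$(b)$. This proves the claim.

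Now $e^F$ is a monomial times the exponential of a bounded element, and (O4) and (O5) are covered by Lemma~\ref{subst}$(c)$. Together with the result of the operation we adjoin to $\mathbb F$ all the derivatives of $G$ or $g$ evaluated at the same argument. They lie in the same $K_n$, and $\mathbb F$ stays closed under $d/ds$.

This completes the induction and proves the assertions on zeros and derivatives. Finally, $f\circ g$ is obtained by running the chain that defines $f$ with $g$ in place of $s$.
\end{proof}

\section{Dulac map and time of the elementary vertices}\label{s3}

We use three kinds of charts $(u,v)$: \emph{interior} charts, \emph{edge} charts with $u\ge0$, and \emph{corner} charts with $u,v\ge0$. The coordinates restricted to be nonnegative are the \emph{boundary coordinates}. We denote by $\OO$ the ring of germs that are real analytic functions of the coordinates and of finitely many positive powers of the boundary coordinates. Equivalently, they are absolutely convergent series $\sum c_{ab}u^av^b$ with exponents in a finitely generated semigroup. A \emph{monomial} is a function $u^av^b$ whose exponent is real for a boundary coordinate and an integer otherwise. The changes of coordinates below are invertible within this class, by the analytic implicit function theorem applied to the powers as independent variables.

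In this section $X=G\,X_0$, where $G$ is a monomial times a unit of $\OO$. The transverse sections are coordinate lines, parametrized by the coordinate distance $s$ to the separatrix.

\begin{prop}\label{hyp}
Let $X_0=u\partial_u-v(\lambda+R)\partial_v$ in a corner chart, with $\lambda>0$, $R\in\OO$ and $R(0,0)=0$. Then the Dulac map and the Dulac time of $X$ belong to $\HH$.
\end{prop}

\begin{proof}
By symmetry it suffices to follow the orbits with $u$ increasing. Multiplying $v$ by a unit that depends on $u$, and then $u$ by a unit that depends on $v$, we make $R$ vanish on both axes. Then $R$ is divisible by $(uv)^\delta$. After a rescaling all the series converge absolutely at $u=v=2$, and the sections are $v=1$ and $u=1$.

Put $s=e^{-\zeta_0}$, $u=e^{-\zeta}$, $\tilde v=e^{\lambda(\zeta-\zeta_0)}$ and $v=\tilde ve^\phi$. The orbit is given by
\[
\phi(\zeta)=\int_{\zeta_0}^\zeta R(u,\tilde ve^\phi)\,d\zeta .
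\]
We let $\zeta_0$ vary in a quadratic domain and $\zeta$ in the segment $[\zeta_0,0]$. There $|u|,|\tilde v|\le1$ and $|u\tilde v|\le e^{-c\re\zeta_0}$. So the right-hand side is a contraction of $\{\sup|\phi|\le1/2\}$, with size and Lipschitz constant $O(e^{-c\re\zeta_0})$. The solution is holomorphic in $\zeta_0$.

Let $\mathcal R$ be the ring of functions of $(\zeta,\zeta_0)$ that, for every $M$, differ by $O(e^{-M\re\zeta_0})$ from a finite sum of terms
\[
\zeta^i\zeta_0^je^{\gamma\zeta_0}u^p\tilde v^qA(u,\tilde v),
\]
where $\gamma,p,q\in\R$ and $A\in\OO$ converges absolutely at $(1,1)$. Evaluation at $\zeta=0$ or at $\zeta=\zeta_0$ sends $\mathcal R$ to functions with a Dulac expansion.

The ring $\mathcal R$ is stable under $\int_{\zeta_0}^\zeta$. Indeed, the monomials $u^a\tilde v^b$ with $\min(a,b)\ge M$ contribute $O(e^{-cM\re\zeta_0})$. For the others we have $\partial_\zeta(u^a\tilde v^b)=(\lambda b-a)u^a\tilde v^b$, and the nonzero numbers $\lambda b-a$ are bounded away from $0$. Hence they can be integrated term by term, by parts if $i>0$.

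Expanding $R(u,\tilde ve^\phi)$ in powers of $\phi$, we see that the Picard iterates lie in $\mathcal R$, and so does their limit $\phi$. Therefore the Dulac map $e^{-\lambda\zeta_0+\phi(0)}$ and the Dulac time $\pm\int_0^{\zeta_0}d\zeta/G$ are almost regular functions of $\zeta_0=-\log s$.
\end{proof}

There are two kinds of semi-hyperbolic vertices. We call the center variable $t\ge0$, and we take $\kappa>0$ and $A,B\in\OO$.
\begin{itemize}
\item[(S1)] In an edge chart, $X_0=t^{\kappa+1}\partial_t-B(t,v)\partial_v$ with $B(0,0)=0<\partial_vB(0,0)$, and $G$ is a power of $t$ times a unit.
\item[(S2)] In a corner chart, $X_0=A(t,v)\,t\partial_t-v\partial_v$, where $A(t,0)$ is $t^\kappa$ times a positive unit.
\end{itemize}

\begin{prop}\label{semi}
In cases {\rm(S1)} and {\rm(S2)}, the Dulac map, its inverse and the Dulac time belong to $\HH$.
\end{prop}

\begin{proof}
\emph{Step 1. Preparation.} In case (S1) we first linearize $B(0,v)\partial_v$. Then finitely many changes $v\mapsto v+t^\gamma\phi(v)$, with $0<\gamma\le\kappa$, give $B=b(t)v+O(t^{\kappa+\delta})$ with $b(0)>0$.

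In case (S2) let $A_\gamma(v)$ be the coefficient of $t^\gamma$ in $A$. The change $t\mapsto t\exp(t^\gamma\phi(v))$, with $v\phi'=A_\gamma(v)-A_\gamma(0)$, makes this coefficient constant and otherwise alters only terms of higher order in $t$. Doing so successively for $0\le\gamma\le2\kappa$, we get $A=t^\kappa/b(t)+O(t^{2\kappa+\delta})$.

In both cases we take as independent variable
\[
w=-\int b(t)\,t^{-\kappa-1}dt,
\]
which is $t^{-\kappa}$ times a positive unit plus a multiple of $\log t$. Put $\omega=\log w$. By the implicit function theorem, $\log t+\omega/\kappa$ is an analytic function of $\omega e^{-\omega}$ and of finitely many $e^{-\gamma\omega}$ with $\gamma>0$. So $\log t$ and the powers of $t$ are almost regular functions of $\omega$.

The orbits satisfy $dv/dw=v+O(t^{\kappa+\delta})$ in case (S1), and $dv/dw=v(1+q)$ with $q=O(t^{\kappa+\delta})$ in case (S2). Let $Y=v$ in the first case. In the second let $Y=(v^{\beta_1},\dots,v^{\beta_d})$, with $\beta_1=1$, be the list of the powers of $v$ that occur. Then
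\begin{equation}\label{sys}
\frac{dY}{dw}=\beta Y+\rho(t,Y),\qquad\beta=\operatorname{diag}(\beta_i),\quad\beta_i\ge0,\quad\rho=O(|w|^{-1-\delta}).
\end{equation}
Here $\rho$ belongs to the ring $\mathcal A$ of finite sums of terms $t^\gamma(\log t)^kH$, where $\gamma\in\R$ and $H$ is analytic in $Y$ and in finitely many positive powers of $t$.

\emph{Step 2. Formal solutions and the time.} Let $L$ be the derivative with respect to $w$ along \eqref{sys}. We claim that, for $\nu\in\R$ and $H\in\mathcal A$, the equation $(L-\nu)E=H$ can be solved in $\mathcal A$ up to any prescribed order in $t$.

It suffices to treat a term $c(t)H(Y)$. The nonzero numbers $\beta\cdot j-\nu$, with $j$ a multi-index, are bounded away from $0$. So $H=H_1+(\beta Y\cdot\partial_Y-\nu)H_2$, where $H_1$ collects the monomials $Y^j$ with $\beta\cdot j=\nu$. We take $E=cH_2+H_1\int c\,dw$. The order in $t$ of the error exceeds that of $c$ by a fixed positive amount, and iteration proves the claim.

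The time $\tau$ satisfies $d\tau/dw=v^{-\nu}H$ with $H\in\mathcal A$. Here $\nu=0$ in case (S1). In case (S2) we can take $\nu\ge0$, since positive powers of $v$ can be included in $Y$. The same iteration gives $E\in\mathcal A$ with $(L-\nu-\nu q)E=H+O(|w|^{-1-\delta})$. Then $Z=v^\nu\tau-E$ satisfies $dZ/dw=\nu Z+\nu qZ+O(|w|^{-1-\delta})$. We append $Z$ to $Y$, and the enlarged system still has the form \eqref{sys}. Fix $r>0$ such that $\rho$ is holomorphic on the polydisc $|Y|\le3r$.

\emph{Step 3. Sectorial linearization.} We work on the Riemann surface of $\log w$. For $m\in\Z$ we follow the solution through $(w,Y)$ along the vertical ray of direction $(m+\frac12)\pi$, and we define
\[
h_m(w,Y)=\lim_{w'\to\infty}e^{\beta(w-w')}Y(w')=Y+\int_w^\infty e^{\beta(w-w')}\rho\,dw' .
\]
The exponentials have modulus one on the ray. Suppose that the ray stays in the domain of $t(w)$ and at a large distance $d$ from the origin. Then $h_m$ is defined and holomorphic for $|Y|\le2r$, and $h_m-Y=O(d^{-\delta})$ uniformly in $m$. Along a solution, $e^{-\beta w}h_m$ is holomorphic and constant on vertical lines. Hence $Lh_m=\beta h_m$.

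Both $h_{m-1}$ and $h_m$ are defined on a half-plane $(-1)^m\re w\ge d$ around $\arg w=m\pi$. Regard their difference $\Delta$ as a function of $w$ and $h=h_{m-1}$, with $|h|\le3r/2$. It is bounded, it tends to $0$ as $|\re w|\to\infty$, and it satisfies $(\partial_w+\beta h\cdot\partial_h)\Delta=\beta\Delta$. So the coefficient of $h^j$ in $\Delta_i$ is a multiple of $e^{(\beta_i-\beta\cdot j)w}$, and it vanishes unless this exponential decays in the half-plane. Cauchy's estimates on the boundary line now give
\begin{equation}\label{stokes}
|h_m-h_{m-1}|\le Ce^{-c(|\re w|-d)}\quad\text{for }|Y|\le r,
\end{equation}
with constants independent of $m$ and $d$.

Fix $Y_0$ with $|Y_0|\le r$. We claim that the components of $g=h_0(\cdot,Y_0)$ are lateral sums. Take a partition of unity $\chi(\,\cdot-m\pi)$ with $\chi$ supported in $(-\pi/8,9\pi/8)$, and put
\[
\tilde g=\sum_m\chi(\arg w-m\pi)\,h_m(w,Y_0).
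\]
For $\omega$ in a small enough quadratic domain we can use \eqref{stokes} with $d=|w|/10$ near each direction $m\pi$. This gives condition $(b)$ of Definition~\ref{special}. Together with \eqref{stokes} for $m=0$ and fixed $d$, it also gives condition $(c)$ with $\theta=5\pi/4$.

By Step 2 there is $E_M=Y+o(1)$, with components in $\mathcal A$, such that $(L-\beta)E_M=O(|w|^{-M-1})$. Integration along the ray yields $h_m-E_M=O(|w|^{-M})$ on the support of the $m$th term of $\tilde g$. This gives condition $(a)$ and proves the claim.

\emph{Step 4. Conclusion.} Let the orbit enter at $(t,v_0)$, and choose the origin of time so that $Z=0$ there. This fixes $Y_0$. Let it leave through $t=t_1$, where $w_1=w(t_1)$ is large. At the exit point $Y_{\rm out}$ we have
\begin{equation}\label{exit}
h_0(w_1,Y_{\rm out})=e^{\beta(w_1-w)}g(w).
\end{equation}
The right-hand side tends to $0$ as $t\to0$. This includes its $Z$-component when $\nu=0$, because $g\to Y_0$. Since $h_0(w_1,\cdot)$ is a biholomorphism close to the identity, (O2), (O3) and (O5) show that $Y_{\rm out}$ has its components in $\CC$, as functions of $t$. Hence the Dulac map belongs to $\HH$. So does the Dulac time, which is, up to sign, the increment of $\tau=v^{-\nu}(Z+E)$.

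It remains to invert the Dulac map. Let $s$ be the parameter on the exit section. The first component of the left-hand side of \eqref{exit} is $s$ times a nonvanishing analytic function of positive powers of $s$. Taking logarithms, we obtain
\[
w-\eta(w)=\xi,\qquad\eta=\log(g_1/v_0),
\]
where $\xi\in\CC$, $\xi+\log s$ is bounded, and $\eta$ is a lateral sum tending to $0$.

On slightly smaller domains, the equation $\eta^*(\xi)=\eta(\xi+\eta^*(\xi))$ and the analogous one for the companions are solved by contraction. The solution $\eta^*$ is a lateral sum. Condition $(a)$ of Definition~\ref{special} follows by iteration and Taylor's formula, because each iteration gains a factor $1/\xi$. Condition $(b)$ follows by implicit differentiation, and $(c)$ by subtracting the two equations. Thus $w=\xi+\eta^*(\xi)\in\HH$ by (O5), and $t\in\HH$ by (O4) applied to $\log w$.
\end{proof}

\section{Proofs of Theorems \ref{D} and \ref{A}}\label{s4}

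\begin{proof}[Proof of Theorem \ref{D}]
We lift the orbits to the compact surface $\mathcal M$ of Proposition~\ref{red} and assume that they converge to a compact set $\Gamma$ in the Hausdorff metric. We examine the points of $\mathcal M$ according to Definition~\ref{reduced}.

A point of type (E2) with $\partial_vB(0)/A(0)>0$ is a node. If $\partial_vB(0)/A(0)\le0$, then there is an invariant curve $v=\phi(u)$ with $\phi\in\OO$, which is $v=0$ when $v$ divides $B$. It is given by the unstable manifold of the analytic system satisfied by $v$ and the powers of $u$. Straightening it, we regard each of its sides as a corner.

At a corner, after exchanging the coordinates if necessary, $X_0$ is a unit times $Au\partial_u-v\partial_v$. If $A(u,0)$ is identically zero or negative, then the nearby orbits stay in the chart and tend to its boundary. If it is positive, we are in the situation of Proposition~\ref{hyp} or in case (S2). Likewise, a point of type (E3) is a topological node, or is of type (S1), or consists of two corners.

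At the remaining points $X_0$ is nonsingular. If it is transverse to a curve of zeros or poles of $X$, then no periodic orbit passes near the point.

Consequently, near each point of $\Gamma$ the orbits $\gamma_k$ either cross a flow box of $X_0$ in which the boundary and the zeros and poles of $X$ are invariant, or cross one of the hyperbolic sectors of Section~\ref{s3}. There are finitely many of these sectors, by compactness. By the Jordan curve theorem, a periodic orbit meets each transverse arc in the domain of $X$ at most once. So, after passing to a subsequence, all the $\gamma_k$ follow the same finite cyclic sequence of flow boxes and sectors. Since they are distinct, we can also assume that on each intermediate section their crossing points converge strictly monotonically. We parametrize each section by the coordinate distance to the limit point.

In a flow box, the powers of the transverse coordinate satisfy an analytic system. So the transition map and the transition time, including the changes of chart, are powers of $s$ times analytic functions of positive powers of $s$. They belong to $\HH$. The same is true in the sectors, whichever way they are crossed, by Propositions~\ref{hyp} and~\ref{semi} and Theorem~\ref{C}.

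Let $D_1,\dots,D_N$ and $T_1,\dots,T_N$ be the successive maps and times. By Theorem~\ref{C}, the return map $D_N\circ\dots\circ D_1$ and the return time $\sum_iT_i\circ D_{i-1}\circ\dots\circ D_1$ belong to $\HH$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Given infinitely many distinct periodic orbits, let $P,T\in\HH$ be the return map and the return time provided by Theorem~\ref{D}. Since $P(s)-s$ vanishes at the points $s_k\to0$, it is identically zero by Theorem~\ref{C}. So all but finitely many orbits of the subsequence lie in the same period annulus. This excludes infinitely many limit cycles and infinitely many period annuli.

If all the given orbits were critical, then $T'\in\HH$ would vanish at the points $s_k$ and hence be identically zero. This is impossible, because the $s_k$ would be isolated zeros of $T'$.
\end{proof}

\appendix
\section{A Phragm\'en--Lindel\"of principle}\label{apA}

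Let $p,q_+,q_-\in\h$ be positive, with $p\to\infty$ and $q_\pm\asymp p$. We put
\[
S=\{x>x_0,\ -1/q_-(x)<y<1/q_+(x)\},\qquad\theta=\frac1{q_-}+\frac1{q_+},\qquad\Theta(x)=\exp\int^x\frac{\pi}{\theta}.
\]
We use Warschawski's asymptotic formula \cite{War}. Consider a strip of width $\theta(x)$ whose boundary functions $y_\pm(x)$ have derivatives of bounded variation that tend to $0$ and satisfy $\int^\infty y_\pm'^2/\theta<\infty$. Then its conformal map onto $|\im Z|<\pi/2$ that preserves the ends satisfies
\[
Z(x+iy)=\text{const}+\int^x\frac\pi\theta+\frac{i\pi}{\theta}\Big(y-\frac{y_++y_-}2\Big)+o(1)\quad\text{as }x\to+\infty .
\]
These hypotheses hold for $S$, continued horizontally to the left. Indeed, $y_\pm'=O(p'/p^2)$ is monotone, and $p'/p^{3/2}$ is integrable and bounded.

\begin{lem}\label{PL}
Let $E\in\h$ with $E/\Theta\to+\infty$. Let $f$ be a bounded $C^1$ function on $S$ such that $\db f=O(e^{-E(x)})$ and, on the real axis, $f=O(e^{-M\Theta})$ for every $M$. Then:
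\begin{enumerate}[$(a)$]
\item $f(x)=O\big(\exp(-cE(x-C/p(x)))\big)$ for some $c,C>0$;
\item $f(z)=O\big(\exp(-M\Theta(x)p(x)\operatorname{dist}(z,\partial S))\big)$ for every $M$;
\item if $f$ is holomorphic, then $f=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w=e^Z$, normalized so that $|w|\sim\Theta(x)$. It maps the real axis eventually into a sector $|\arg w|\le\pi/2-c$. For large $v$ let $S_v=\{\re w>v\}\subset S$, and take $0<M\le\frac14\inf_{S_v}E/\Theta$.

The function $g=fe^{M(w-v)}$ satisfies $|\db g|\le Ce^{-E/2}$ on $S_v$. Subtracting the Cauchy transform of $\db g$, which is bounded independently of $M$ and $v$, we obtain a holomorphic function of $w$ on the half-plane $\re w>v$. It is of exponential type, it is bounded on the boundary line independently of $M$ and $v$, and it is bounded on the image of the real axis.

This image divides the half-plane into two regions, each of which eventually lies in a sector of opening less than $\pi$. By the classical Phragm\'en--Lindel\"of theorem the function is bounded. Hence it is bounded by its supremum on the boundary line, and
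\begin{equation}\label{three}
|f|\le Ce^{-M(\re w-v)}\quad\text{on }S_v,
\end{equation}
with $C$ independent of $M$ and $v$.

To prove $(a)$ at a real point $x_1$ we take $v=\frac12\re w(x_1)\ge c\,\Theta(x_1)$. Then $x\ge x_2:=x_1-C/p(x_1)$ on $S_v$. Since $E/\Theta$ increases, we can take $M=E(x_2)/(4\Theta(x_2))$, and $(a)$ follows.

By \eqref{three}, $f=O(e^{-M\re w})$ on $S$ for every $M$. After rescaling by $p(x)$ near $x$, the strip has width comparable to $1$ and its boundary has slope and curvature tending to $0$. Harnack's inequality and Hopf's lemma give $\re w\ge c\,\Theta\,p\operatorname{dist}(z,\partial S)$, which proves $(b)$.

If $f$ is holomorphic then \eqref{three} holds for fixed $v$ and every $M$, which proves $(c)$.
\end{proof}

\section{Reduction of singularities with real exponents}\label{apB}

We consider compact surfaces with corners, covered by charts of the three kinds in Section~\ref{s3}. The changes of chart preserve $\OO$ and send boundary coordinates to monomials times units.

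We use two kinds of blow-up. At an interior point we use polar coordinates. At a boundary point, the \emph{subdivision along slopes} $0<\gamma_1<\dots<\gamma_k$ replaces the point by a chain of edges with coordinates $Y=v/u^{\gamma_i}$. At an edge point this is done on both sides of $v=0$, and the last edge has coordinate $Y\in\R$.

If the slopes include those of the Newton polygon of $H\in\OO$, then $H$ becomes a monomial times a unit at each new corner, and also at the point $Y=0$ of the last edge. With one more slope we can arrange that, of two given monomials, one divides the other at each of these points. The argument below is the Newton polygon method; compare \cite{MRS} for functions.

\begin{defi}\label{reduced}
A point is \emph{reduced} if, in some chart centered at it, $X=G\,X_0$ with $G=u^ev^n\cdot\text{unit}$ and one of the following holds, where $A,B\in\OO$.
\begin{itemize}
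\item The point is interior, $e=0$, and $X_0$ is $\partial_u$ or $\partial_v$.
\item The point is a corner, $X_0=Au\partial_u+Bv\partial_v$, and $(A(0),B(0))\ne(0,0)$.
\item The point is on an edge, $X_0=Au\partial_u+B\partial_v$, and one of these holds:
\begin{enumerate}[(E1)]
\item $B(0)\ne0$;
\item $B(0)=0\ne A(0)$;
\item $B(0)=0\ne\partial_vB(0)$ and $A=u^a\cdot\text{unit}$ with $a>0$.
\end{enumerate}
In (E2) and (E3) we also require that $v$ divides $B$ if $n\ne0$.
\end{itemize}
\end{defi}

\begin{prop}\label{red}
Every nonzero vector field with real exponents lifts to a compact surface with corners $\mathcal M$ all of whose points are reduced. The interior of $\mathcal M$ is $U$ minus finitely many points, none of which lies on a periodic orbit.
\end{prop}

\begin{proof}
We resolve the union of $\{F_1\cdots F_k=0\}$ and the line at infinity, and we cut along its total transform. This makes $U$ the interior of a compact surface with corners, on which the components of $X$ are quotients of elements of $\OO$.

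Call a point \emph{resolvable} if, after finitely many blow-ups over it, all the points over it are reduced. Being reduced is an open condition, so a resolvable point has a punctured neighborhood of reduced points. Hence a compact set of resolvable points contains only finitely many non-reduced ones. It thus suffices to prove that every point is resolvable, and a point is resolvable if all the points over it after one blow-up are. Interior points at which $X$ is analytic and nonzero are reduced, so they are never blown up.

\emph{Step 1. Edge points at which $X=u^e\cdot\text{unit}\cdot(u^{a+1}\partial_u+B\partial_v)$ with $a\ge0$ and $B\in\OO$.}

We cancel the common powers of $u$. If $a=0$ the point is reduced. Otherwise let $m<\infty$ be the order of $B(0,v)$. If $m\le1$ the point is reduced, so let $m\ge2$ and argue by induction on $m$.

A change $v\mapsto v-\phi(u)$ adds to $B$ a function of $u$ only, so we can arrange that $\partial_v^{m-1}B(u,0)\equiv0$. Let $\gamma$ be the minimum of $a/(m-1)$ and of the numbers $b/(m-j)$, where $u^bv^j$ runs over the terms of $B$ with $j<m$. We subdivide along $\gamma$. The two new corners are reduced.

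On the new edge the vector field has the same form, with $a-\gamma(m-1)$ in place of $a$. If this number is zero we are done. If it is positive, then the new $B(0,Y)$ is a polynomial of degree $m$ with no term of degree $m-1$ and with some term of lower degree. Its roots have multiplicity less than $m$, and the induction applies.

\emph{Step 2. Boundary points at which $X(u)$ and $X(v)$ have monomial denominators, and $X(\varpi)/\varpi$ is a monomial times a unit for some monomial $\varpi$ that vanishes exactly on the boundary.}

We subdivide so that, at each new corner and at the point $Y=0$ of the last edge (if there is one), the functions $X(\varpi)/\varpi$ and $X(v)/v$ are monomials times units, or zero, and one divides the other. The logarithmic derivatives along $X$ of the new coordinates are independent linear combinations of these two functions. So the corners are reduced.

At $Y=0$ we get $X_0=Au\partial_u+BY\partial_Y$, with $A=u^aY^j\cdot\text{unit}$ and $(A(0),B(0))\ne(0,0)$. This is (E2) if $a=j=0$, and (E3) if $a>0=j$. If $j\ge1$ it is (E1), after moving a factor $Y$ into $G$. Step~1 applies to all the other points of the new edges.

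\emph{Step 3. Arbitrary edge points.}

Write $X(u)/u=A/C$ and $X(v)=B/C$ with $A,B,C\in\OO$. Replacing $u$ by $ue^v$ if necessary, we have $A\ne0$. Let $H$ be the quotient of $AC$ by the largest power of $u$ that divides it, and let $m$ be the order of $H(0,v)$. If $m=0$ then Step~1 applies.

Otherwise we arrange that $\partial_v^{m-1}H(u,0)\equiv0$. If $H=v^m\cdot\text{unit}$, then $A$ and $C$ are monomials times units and Step~2 applies. If not, we subdivide along the first slope of the Newton polygon of $H$. Step~2 applies to the new corners, with $\varpi=u$. On the new edge $m$ decreases, as in Step~1, and we conclude by induction.

\emph{Step 4. Corners and interior points.}

At a corner we subdivide so that, at the new corners, $X(u)/u$ and $X(v)/v$ are monomials times units, or zero, and one divides the other. These corners are reduced, and Step~3 applies to the new edges. At an interior point, one polar blow-up produces only edge points.
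\end{proof}

\begin{thebibliography}{99}
\bibitem{CD} C. Chicone, F. Dumortier, \emph{Finiteness for critical periods of planar analytic vector fields}, Nonlinear Anal. 20 (1993), 315--335.
\bibitem{Dy} E. Dyn'kin, \emph{The pseudoanalytic extension}, J. Anal. Math. 60 (1993), 45--70.
\bibitem{Ec} J. \'Ecalle, \emph{Introduction aux fonctions analysables et preuve constructive de la conjecture de Dulac}, Hermann, 1992.
\bibitem{GKS} Z. Galal, T. Kaiser, P. Speissegger, \emph{Ilyashenko algebras based on transserial asymptotic expansions}, Adv. Math. 367 (2020).
\bibitem{vdH} J. van der Hoeven, \emph{Transseries and real differential algebra}, Lecture Notes in Math. 1888, Springer, 2006.
\bibitem{Il} Yu. Ilyashenko, \emph{Finiteness theorems for limit cycles}, Transl. Math. Monogr. 94, Amer. Math. Soc., 1991.
\bibitem{KRS} T. Kaiser, J.-P. Rolin, P. Speissegger, \emph{Transition maps at non-resonant hyperbolic singularities are o-minimal}, J. Reine Angew. Math. 636 (2009), 1--45.
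\bibitem{MS} P. Marde\v si\'c, M. Saavedra, \emph{Non-accumulation of critical points of the Poincar\'e time on hyperbolic polycycles}, Proc. Amer. Math. Soc. 135 (2007).
\bibitem{MSV} D. Mar\'{\i}n, M. Saavedra, J. Villadelprat, \emph{Non-bifurcation of critical periods from semi-hyperbolic polycycles of quadratic centers}, arXiv:2105.10009.
\bibitem{MV} D. Mar\'{\i}n, J. Villadelprat, \emph{Asymptotic expansion of the Dulac map and time for unfoldings of hyperbolic saddles: Coefficient properties}, arXiv:2105.09785.
\bibitem{MV2} D. Mar\'{\i}n, J. Villadelprat, \emph{The criticality of reversible quadratic centers at the outer boundary of its period annulus}, arXiv:2203.12966.
\bibitem{MRS} R. Mart\'{\i}n Villaverde, J.-P. Rolin, F. Sanz S\'anchez, \emph{Local monomialization of generalized analytic functions}, RACSAM 107 (2013).
\bibitem{MR} J. Martinet, J.-P. Ramis, \emph{Probl\`emes de modules pour des \'equations diff\'erentielles non lin\'eaires du premier ordre}, Publ. Math. IH\'ES 55 (1982), 63--164.
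\bibitem{OA} OpenAI, \emph{Uniform bounds for planar polynomial limit cycles}, preprint, 2026, github.com/openai/math.
\bibitem{RSS} J.-P. Rolin, T. Servi, P. Speissegger, \emph{Multisummability for generalized power series}, Canad. J. Math. 76 (2024).
\bibitem{Ro} M. Rosenlicht, \emph{Hardy fields}, J. Math. Anal. Appl. 93 (1983), 297--311.
\bibitem{Sp} P. Speissegger, \emph{Quasianalytic Ilyashenko algebras}, Canad. J. Math. 70 (2018).
\bibitem{Wa} J. Wang, \emph{A potential system with infinitely many critical periods}, arXiv:2210.10245.
\bibitem{War} S. E. Warschawski, \emph{On conformal mapping of infinite strips}, Trans. Amer. Math. Soc. 51 (1942), 280--335.
\bibitem{Ye} M. Yeung, \emph{On the monograph ``Finiteness Theorems for limit cycles'' and a special case of alternant cycles}, arXiv:2402.12506.
\end{thebibliography}
\end{document}
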